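\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\gen}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{On Groups with Indexed Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated torsion--free group with indexed word problem is shown to be free unless it contains a noncyclic subgroup of the rationals. The main step is to deduce word hyperbolicity from the grammar.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A grammar for a language attached to a group can determine the geometry of the group. The word problem is context--free exactly when the group is virtually free~\cite{MS,Du}, and some regular combing has a context--free multiplication table exactly when the group is word hyperbolic~\cite{G2}. Aho's indexed languages~\cite{Aho}, those accepted by nested stack automata, are a natural next class. Whether a group with indexed word problem must be virtually free is an old question; see~\cite{GS}. We answer it for virtually torsion--free groups without infinitely divisible elements of infinite order.

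\begin{theorem}\label{main}
Let $G$ be a finitely generated virtually torsion--free group which contains no copy of a noncyclic subgroup of $\mathbb Q$. The word problem of $G$ is indexed if and only if $G$ is virtually free.
\end{theorem}

The condition on subgroups holds whenever abelian subgroups are finitely generated. Thus Theorem~\ref{main} applies to all finitely generated subgroups of $GL_n(\mathbb Z)$, of mapping class groups and of $Out(F_n)$, and to virtually torsion--free CAT(0) groups. Finite presentability is not assumed. Theorem~\ref{main} is a consequence of the next three results, of which Theorem~\ref{hyp} is the principal one.

\begin{theorem}\label{central}
A finitely generated group with indexed word problem and a central element of infinite order is virtually cyclic.
\end{theorem}

\begin{theorem}\label{hyp}
Let $G$ be a one--ended torsion--free group in which centralizers of nontrivial elements are cyclic. If the word problem of $G$ is indexed, then $G$ is word hyperbolic.
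\end{theorem}

\begin{theorem}\label{free}
No one--ended torsion--free word hyperbolic group has indexed word problem.
\end{theorem}

Indeed, having indexed word problem does not depend on the generators and passes to finitely generated subgroups, so in Theorem~\ref{main} we may take $G$ torsion--free. By Theorem~\ref{central} centralizers are locally cyclic, and by hypothesis they are then cyclic. If $G$ were not free, the theorems of Stallings and Grushko would give a one--ended free factor, contrary to Theorems~\ref{hyp} and~\ref{free}. The converse holds because context--free languages are indexed. We do not settle the question for all groups outside the scope of Theorem~\ref{main}.

Gilman and Shapiro~\cite{GS} proved virtual freeness for accessible groups whose word problem is accepted by a deterministic nested stack automaton with limited erasing. Yuyama~\cite{Yu} showed that the word problem of $\mathbb Z^3$ is not in a certain subclass of the indexed languages, the well--nested multiple context--free ones. He lists as open the conjecture of Marsh and of Elder~\cite{El} that the word problem of $\mathbb Z^2$ is not indexed. That conjecture is a case of Theorem~\ref{central}.

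As in~\cite{MS} we regard a derivation as a triangulation of a loop. The proof of Theorem~\ref{hyp} rests on the fact that a derivation of a randomly perturbed loop must record the perturbations, and so cannot be short. A long derivation yields a relation $w_1^\lambda\cdots w_m^\lambda=1$ valid for all $\lambda$. The same method shows that all such relations cancel formally (Lemma~\ref{bp}), and this is impossible along a fat quadrilateral.

Lemma~\ref{shrink} is modeled on Gilman's shrinking lemma~\cite{G1}; a related use of minimal subsequences appears in~\cite{Yu}. Lemma~\ref{saw} is in the spirit of the re--pairing bound of Chistikov and Vyalyi~\cite{CV}; see also~\cite{B+}.

\section{Preliminaries}\label{defs}

Throughout $G$ has indexed word problem over a finite generating alphabet with formal inverses, and $\abs g$ is word length. The \emph{value} of a word or path is the element it represents.

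\subsection{Indexed Grammars}

Fix a grammar for the nonempty words of value $1$ with productions $A\to BC$, $A\to a$, $A\to Bf$ and $Af\to B$~\cite{Aho}. A nonterminal $A[\sigma]$ carries a stack $\sigma$. The four kinds of production respectively copy the stack, discard it, push $f$, and pop $f$. Call $A$ \emph{productive} at $\sigma$ if the set $L(A,\sigma)$ of words derived from $A[\sigma]$ is nonempty, and \emph{useful} at $\sigma$ if $A[\sigma]$ occurs in a complete derivation. In the second case the words of $L(A,\sigma)$ are interchangeable in a word of value $1$, so they have a common value $A(\sigma)$.

A \emph{symbol} is a letter, a nonterminal, or the formal inverse of a nonterminal. Let $N$ be the number of symbols. A word $V$ in symbols useful at $\sigma$ has a value $V(\sigma)$.

The \emph{type} of $\sigma$ consists of its sets of productive and of useful nonterminals. Write $\sigma\sim\sigma'$ for equality of types. Then $\pi\sigma\sim\pi\sigma'$ for every $\pi$, since the part of a derivation in which $\sigma$ is not popped remains valid when $\sigma$ is changed. The same is true if we refine types by including the images of the sets $L(A,\sigma)$ in a fixed finite monoid. Refinement does not change $N$. Write $V\equiv_\sigma W$ if $V(\sigma')=W(\sigma')$ for all $\sigma'\sim\sigma$.

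\begin{lemma}\label{shrink}
For each $b$ there is $C_b$ with the following property. Suppose $V\equiv_\sigma W$, where $W$ has length at most $b$, and at most $b$ nonterminal positions of $V$ are marked. Then $V'\equiv_\sigma W$ for a word $V'$ of length at most $C_b$, obtained by inserting letters into a subsequence of $V$ which contains the marked positions.
\end{lemma}

\begin{proof}
Fix the type, $W$, and the number of marks. Delete the letters from all the words $V$ in question. By Higman's lemma~\cite{Hi} only finitely many of the resulting marked words are minimal for the subsequence order. Choose one $V'$ for each.
\end{proof}

Put $C=C_1$. We call the terms of the subsequence \emph{selected}.

\subsection{Polygons}

A \emph{loop} is a closed path in the Cayley graph with one additional \emph{base edge} of value $1$. For each loop fix a derivation. A \emph{polygon} $P$ is a partition of the loop into at least three arcs, its \emph{sides}, together with a stack $\sigma_P$ and a symbol on each side whose value at $\sigma_P$ is the value of that side. We require that the boundary word $V$ satisfy $V\equiv_{\sigma_P}1$, and that a side avoiding the base edge either be an edge labelled by its letter or be derived from its symbol. Abbreviate $\equiv_{\sigma_P}$ to $\equiv_P$.

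\begin{lemma}\label{tree}
Each loop has a binary tree of polygons with these properties.
\begin{enumerate}
\item The sides of the top polygon are the edges, and the leaves are triangles.
\item The children of $P$ are obtained by cutting $P$ along a diagonal.
\item If $Q$ is a child of $P$, then $\sigma_Q=\pi\sigma_P$ for some $\pi$. If a side of $Q$ has symbol $y$ and consists of the sides $V$ of $P$, there is a symbol $x$ with $y(\pi\sigma)=x(\sigma)=V(\sigma)$ for all $\sigma\sim\sigma_P$. If the side avoids the base edge, $x[\sigma_P]$ derives it or is its letter.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a connected part of the derivation tree in which all stacks extend $\sigma$, the top node has stack $\sigma$, and each bottom node is a letter or has stack $\sigma$. It gives a polygon whose symbols are the bottom nodes and the inverse of the top node. Replacing $\sigma$ by a stack of the same type shows that the boundary word is $\equiv_\sigma1$.

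Begin with the whole tree. If a node with stack $\sigma$ spans a diagonal, cut there. If there is none and the polygon is not a triangle, some $f$ is pushed above the first branching and is popped only along sides. Trimming the unbranched ends then gives the same partition with stack $f\sigma$. Repeat until a cut is possible. In (3), $x$ is the symbol before trimming.
\end{proof}

From now on polygons are members of this tree, and its leaves are the triangles of the loop. By (3) a relation $\equiv_Q$ among sides of $Q$ \emph{pulls back} to any ancestor of $Q$. A child has one new side, and by Lemma~\ref{shrink} its value is a product of at most $C$ letters and selected sides of the parent contained in it.

Suppose edges have weights. The \emph{central branch} always passes to a child whose new side has at most half the total weight. Its last polygon has a side with at least a third of the weight.

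\subsection{Ultrapowers}

In Sections~\ref{pumps}--\ref{hypsection} we work in an ultrapower; see~\cite{Go}. A number is \emph{limited} if it is bounded by a standard number, and \emph{near} means at limited distance. Constants are standard. Loops are internal and have length comparable to an unlimited number $n$. An internal set or a quantity is \emph{negligible} if its size divided by $n$ is infinitesimal, and \emph{appreciable} otherwise. \emph{Null} and \emph{almost every} refer to the Loeb measure of counting measure divided by $n$. A negligible subset of a set of size $O(n)$ can be specified with negligibly many bits.

\section{Central Elements}

In this section we prove Theorem~\ref{central}. First we construct a sequence which cannot be consumed in boundedly many places while its sum stays bounded.

\begin{lemma}\label{saw}
Given $B$ and $D$ there are $L$, $\eta>0$ and periodic real sequences $s_1,\dots,s_4$ of mean zero, with $\abs{s_q}+\eta\le1$, such that the following holds. Let $e_1,e_2,\dots$ be unit vectors in the plane with nondecreasing arguments in $[0,2\pi)$, let $q(i)$ be the quadrant of $e_i$, and put
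\[\xi_i=(s_{q(i)}(i)+\eta_i)e_i,\qquad\abs{\eta_i}\le\eta.\]
Suppose $\emptyset=E_0\subset E_1\subset\cdots$ are unions of at most $B$ intervals of indices with $\abs{E_{t+1}-E_t}\le D$ and $\norm{\sum_{i\in E_t}\xi_i}\le D$. Then $\abs{E_t}<L$ for all $t$.
\end{lemma}

\begin{proof}
Each $s_q$ is a sum of terms of levels $k=1,\dots,2B+1$. The term of level $k$ has mean zero and alternates between a positive and a negative rational value, keeping each for at least $L_k$ indices. Put $L_0=D$. The eight values of level $k$ decrease in modulus by successive factors of at least $20L_{k-1}$, and the sum of $\eta$ and all later moduli is smaller than the last by the same factor. After choosing the eight values put $L_k=2JL_{k-1}$ with $J$ large.

We claim that a period of time in which $E_t$ gains $L_k$ elements contains one in which it gains $L_{k-1}$ elements and one more of its boundary points stays fixed. There are at most $2B$ boundary points, so $L=L_{2B+1}$ will do.

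Take $J$ consecutive stages, each gaining between $L_{k-1}$ and $2L_{k-1}$ elements. The elements gained form at most $4B+8$ intervals on which the quadrant and the term of level $k$ are constant. If an interval gains elements before and after some stage but not during it, that stage proves the claim. Otherwise there are $J'\ge J/(8B+17)$ consecutive stages in each of which exactly the same intervals gain. Let $\alpha$ be the value of level $k$ of largest modulus on these intervals. It belongs to one quadrant, so in these stages it contributes at least $\abs\alpha J'/\sqrt2$ along the bisector of that quadrant. The $\eta_i$ and the other terms of level at least $k$ contribute at most $\abs\alpha J'/5$. By summation by parts the contribution of lower levels is bounded independently of $J$. The total has norm at most $2D$, which is absurd for large $J$.
\end{proof}

Apply the lemma with $B=15NC^2+1$ and $D=3C+3C_B+2$. We consider loops made of alternating \emph{teeth} and \emph{links}. The $i$th tooth has weight $0$ and is associated with $\xi_i$. The $i$th link has weight $100C\cdot4^{i\bmod L}$. Let $\Lambda$ be the weight of a period of $L$ links, and call an arc \emph{short} if its weight is at most $4C\Lambda$.

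\begin{lemma}\label{rough}
No loop of this kind with weight greater than $6\Lambda$ has the following properties.
\begin{enumerate}
\item If an arc has at most half the total weight, and its value is a product of at most $C$ letters and short subarcs, then its weight is at most $20C$ more than the sum of theirs.
\item Subarcs of a short arc which have equal values have weights differing by at most $20C$.
\item If a product of at most $C_B$ letters and short arcs is $1$, then the sum of the $\xi_i$ over the teeth in these arcs has norm at most $2C_B+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the first polygon of the central branch with a side of weight greater than $2\Lambda$. By (1) all its sides are short. Lemma~\ref{shrink} gives a relation $\equiv_Q1$ among letters and at most $C$ sides $X_j$, including that one. Call a side of $Q$ or of an ancestor \emph{big} if it lies in some $X_j$ and contains a link. Let $E_t$ be the set of teeth in big sides of the $t$th polygon of the branch.

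A big side within one period has between one and six times the weight of its last link. By (2) each symbol labels at most three big sides beginning in a given period of a given $X_j$. Hence there are fewer than $B$ big sides. By (1) the parts of a new side outside its selected sides contain no link, so $\abs{E_{t+1}-E_t}\le3C+2$. Pull the relation back to the $t$th polygon, mark the big sides, and apply Lemma~\ref{shrink}. A side which is not big meets at most one tooth, so (3) gives $\norm{\sum_{E_t}\xi_i}\le3C_B+1$. But the big sides of $Q$ contain $L$ teeth, contrary to Lemma~\ref{saw}.
\end{proof}

Let $a$ be central of infinite order, and suppose $H=G/\gen a$ is infinite. It suffices to construct a loop as in Lemma~\ref{rough}.

If $H$ has an element of infinite order, we may pass to a subgroup and assume $G=\mathbb Z^2$. Draw a closed curve around the origin whose teeth are radial segments $n\xi_i$, with $\eta_i=0$, and whose links are circular arcs subtending angles proportional to their weights. Let the number of teeth in each quadrant be the same multiple of all the periods, and let the initial radius $R$ be the total weight divided by $2\pi$. Follow the curve within distance $2$ by a lattice path. For large $n$, (3) holds for all large $R$. Fix $n$ and let $R$ grow. The ends of an arc of weight $\omega$ at most half the total are at least $\omega/2-4$ apart, so the arcs in (1) have bounded weight. On such an arc, projection to the tangent direction at its start gives the weight of every subarc with error at most $5$. This proves (1) and (2).

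Suppose $H$ is periodic. For a large $k$ consider the finite automaton whose states are the geodesic words of length $k$ in $H$, and which reads a letter if the result is geodesic and then keeps the last $k$ letters. Fix a state which occurs infinitely often along a geodesic ray. Let $c$ be a nonempty circuit at this state with trivial image in $H$, and with length divisible by $2\Lambda$ times the period of $s_1$. Consider the circuits at this state whose length is divisible by that of $c$. They include arbitrarily long geodesics $w$. Their images form an infinite rational submonoid of a periodic group, hence a finitely generated subgroup~\cite{AS}, which has one end. So for any $\rho$ and long $w$ one of them, $u$, leads in $H$ from $w$ to $w\inv$ outside the ball of radius $\rho$. Take $j$ so that $c^j$ is as long as $u$.

The word $wuwc^j$ is closed in $H$, and its cyclic subwords of length $k$ are geodesic. Cut it into links, with length as weight. Take all $e_i$ equal to $1$. Put $\eta_i=\eta$ from the middle of the first $w$ to the middle of the second, and $\eta_i=-\eta$ on the other half. Insert as teeth powers of $a$ with exponents $n\xi_i+O(1)$, chosen so that the path closes in $G$.

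As $n\to\infty$ the links contribute only finitely many central elements to the relations in (1) and (3). This proves (3). It also shows that the ends of the arc in (1) have bounded distance in $H$, and that $\sum\eta_i$ over the arc is bounded, with bounds independent of $k$, $\rho$ and $w$. Thus either the arc has bounded weight, or its ends are a bounded distance from a pair of points placed symmetrically about the middles of the two copies of $w$. For large $\rho$ one of these cannot be on $u$ and the other on $c^j$. So both are on the same geodesic $w$, and again the weight is bounded. For large $k$ the arc is geodesic in $H$, and (1) and (2) follow. Theorem~\ref{central} is proved.

\section{Pumps}\label{pumps}

From here through Section~\ref{hypsection}, $G$ is as in Theorem~\ref{hyp}. Write $E(g)$ for the centralizer of $g\ne1$. It is the unique maximal cyclic subgroup containing $g$. It is malnormal, for the square of an element normalizing it centralizes it. A \emph{line} is a left coset in the ultrapower of $E(c)$, with $c$ standard. We use three facts. In them $x$ is arbitrary and the other group elements are standard.
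\begin{enumerate}
\item[(F1)] If $b\ne1$ and $x\inv bx$ is standard, then $x$ is near $E(b)$.
\item[(F2)] If $x\inv bx$ is standard for two noncommuting elements $b$, then $x$ is standard.
\item[(F3)] If $g\inv c^kg'=h\inv d^lh'$ with $c\neq1$ and $k$ unlimited, then $E(g\inv cg)=E(h\inv dh)$, and likewise at the right ends.
\end{enumerate}
For the first two compare $x$ with a standard element having the same effect. For the third compare two standard solutions $(k,l)$.

A side is \emph{huge} if its value is not standard, and \emph{small} otherwise. A \emph{pump} is a sequence of polygons $P_1,P_2,\dots$, indexed by standard integers, each descended from the one before, with finitely many \emph{moving} huge sides $X_1\subset X_2\subset\cdots$. For $s<t$ we require the following.
\begin{enumerate}
\item The stacks $\sigma$ of $P_s$ and $\pi\sigma$ of $P_t$ have the same type.
\item For each moving side, $X_t=AX_sB$ with arcs $A,B$ of limited length, and $X_s$ and $X_t$ have the same symbol $y$.
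\item For all $\lambda\ge0$ we have $y(\pi^\lambda\sigma)=A^\lambda y(\sigma)B^\lambda$. The symbols on the other sides of $P_s$ have the same values at $\pi^\lambda\sigma$ as at $\sigma$.
\end{enumerate}
Passing to a subsequence, we assume that each end of a moving side is stationary or advances at every step. The ends which advance are the \emph{heads}. If $p$ and $q$ are the positions of the $j$th head at two times, in their order along the loop, put $w_j=qp\inv$. Evaluating the boundary word of the earlier polygon at $\pi^\lambda\sigma$ gives
\begin{equation}\label{relation}
w_1^\lambda w_2^\lambda\cdots w_m^\lambda=1\qquad\text{for all }\lambda\ge0 .
\end{equation}

A set of polygons is a forest under descent.

\begin{lemma}\label{pump}
Let $\mathcal P$ be an appreciable set of polygons with negligibly many leaves, and $Z$ a negligible set of vertices. Almost every member of $\mathcal P$ begins an infinite sequence $P_1,P_2,\dots$ in which $P_{t+1}$ is the only child of $P_t$ in the forest $\mathcal P$, and inclusion matches the huge sides of $P_t$ with those of $P_{t+1}$. A subsequence is a pump with no head in $Z$, whose nonmoving sides take only finitely many values. We may require any finite set of huge sides to be moving.
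\end{lemma}

\begin{proof}
Negligibly many members fail to have exactly one child. On the others the child map $\phi$ is injective, so it preserves measure, and the sets of triangles $P-\phi(P)$ are pairwise disjoint. Thus almost all these sets are limited. At most $O(n/K)$ triangles cut the loop into three arcs of length at least $K$, so almost none of these sets contains a triangle with three unlimited arcs. Any $k$ nonoverlapping subpolygons of a polygon have in total at most $2k$ more vertices in $Z$ than it does. Hence negligibly many steps $P\to\phi(P)$ lose a vertex of $Z$. Almost every orbit avoids all the exceptions. By Poincar\'e recurrence it also has a subsequence on which the values of small sides are bounded.

No side of $P_t$ contains two huge sides of $P_1$, since they would be separated by a triangle with three unlimited arcs. This gives the matching. Pass to a subsequence on which the type, the set of symbols on small sides, and their values are constant.

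Call huge sides of $P_t$ with symbols $y,y'$ equivalent if $y\equiv_{P_t}Uy'U'$, where $U,U'$ are words in letters, small symbols and their inverses. Equivalence pulls back, and there are at most $N$ classes, so we may assume the classes do not depend on $t$. They are internal. Only countably many sides ever change, so an infinite class contains a side which never changes. Since $U$ and $U'$ may be chosen independently of $t$, the sides of such a class take finitely many values.

Declare the prescribed sides and those in finite classes to be moving. Pass to a subsequence on which each moving side keeps its symbol, and the set of symbols on the other sides and their values are constant. The nonmoving sides of $P_t$, and the arcs $A,B$, are words in nonmoving sides of $P_s$. Condition (3) now follows from Lemma~\ref{tree} by induction on $\lambda$.
\end{proof}

\section{Codes}\label{codes}

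In this section we show that a derivation has a short description unless it affords a pump with a head.

Suppose that certain arcs avoiding the base edge are called \emph{inner}, and that their subarcs are inner. Inner edges have integer weights between $0$ and $D$. Assume that inner arcs of bounded weight have bounded length, and that the weights of inner arcs with equal values differ by at most $D$. Fix $\Delta\ge4D$ and $T\ge16\Delta$. For a symbol $y$ on an inner side of $P$, let $\norm y$ be the least weight of such a side.

A \emph{thread} from $(y,P)$ is a sequence $y=y_0,y_1,\dots$ of symbols in $P$ and its successive ancestors, such that some inner side with symbol $y_i$ contains a side with symbol $y_{i+1}$, and every $\norm{y_i}$ is within $\Delta$ of $\norm y$. The \emph{state} of $(y,P)$ at an ancestor is the set of pairs $(y_i,\norm{y_i}-\norm y)$ reached there by threads. There are finitely many states, and the state at one polygon determines the states at its ancestors. The \emph{stop} of $(y,P)$ is the nearest ancestor reached by no thread. It exists if $y$ labels a side of weight at least $T/4$. Notice that all sides with symbol $y$ share the same stop.

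Let $Q$ be the stop, and let such a side consist of the sides $V$ of $Q$. A thread reaching the child of $Q$, together with Lemma~\ref{tree}(3), gives
\begin{equation}\label{sync}
V\equiv_Q UxU' .
\end{equation}
Here $x$ is a single symbol, representing the last side of the thread, and $U,U'$ consist of sides of $Q$ in the arcs shed along the thread.

Fix negligibly many disjoint inner sides of weight at least $T/4$, each with a polygon to which it belongs. These are the \emph{roots}. Roots are \emph{nodes}. The sides of weight at least $T/4$ which lie in a node and belong to its stop are also nodes, its children. A child is lighter than its parent by at least $\Delta/2$, for otherwise the sides between them would give a thread. If the roots have total weight $\omega$, there are therefore $O(\omega/\Delta)$ nodes, with an absolute implied constant. Let $\mathcal S$ consist of the polygons of the nodes and their stops.

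\begin{lemma}\label{stops}
Let $Z$ be a negligible set of vertices. Either $\mathcal S$ is negligible, or there is a pump with a head on an inner side and no head in $Z$.
\end{lemma}

\begin{proof}
The leaves of $\mathcal S$ are polygons of roots. If $\mathcal S$ is appreciable, Lemma~\ref{pump} gives a sequence $P_1,P_2,\dots$ avoiding the polygons of roots. Suppose each inner side of $P_t$ contains at most $K$ sides of $P_1$. Each $P_i$ with $i<t$ is the stop of a node. In the chain from a root to this node, consider the first node whose stop is a proper ancestor of $P_t$. That stop is determined by a state at $P_t$. At most $K$ further nodes follow, as they are strictly nested, and their symbols determine their stops. Hence $t$ is bounded in terms of $K$.

Thus inner sides grow by unbounded amounts. The nonmoving ones take finitely many values, so their growth is bounded. Some moving inner side has a head.
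\end{proof}

If $\mathcal S$ is negligible, record the forest $\mathcal S$ and the map on states along each of its edges. Record also the position, symbol and polygon of each root. In our applications all this takes negligibly many bits. We call it the \emph{basic code}. From it and the symbol of a node we can compute the stop of the node once we know its polygon.

Suppose further that the loop contains disjoint arcs of weight $T$, called \emph{blocks}, each assigned one of $M$ \emph{lanes}, and let $K_0$ be a constant less than $T/100$. For a block inside a root consider the smallest node containing its middle half. Divide that node into sides of its stop. One of the division points is in the middle half. Consequently, if
\begin{equation}\label{tiny}
\text{the sides of weight less than $K_0$ in this division weigh at most $T/8$ in all,}
\end{equation}
then a side of weight at least $K_0$ has an end in the middle three quarters of the block. Call it a \emph{witness}.

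\begin{lemma}\label{code}
Suppose the basic code is negligible. Let $\mathcal B$ be a set of blocks with witnesses, such that the value of a witness and the choice of its left or right end determine the lane. Then $\mathcal B$ and its lanes can be specified with $\kappa\omega(\log N)/\Delta$ bits plus a negligible number, where $\kappa$ is an absolute constant.
\end{lemma}

\begin{proof}
For each polygon of $\mathcal S$ list the at most $2N$ lanes determined by its witnesses. Write a bracketed word showing the nesting of the nodes and of the middle halves of the blocks in the roots. Attach to each node its symbol, and to each block either its place in the appropriate list or a sign that it is not in $\mathcal B$.
\end{proof}

\section{Tracks}\label{tracks}

Let $c$ generate a maximal cyclic subgroup. By malnormality the vertices of the Schreier graph $\gen c\backslash G$ may be identified with the conjugates of $\gen c$. Call a cycle in this graph \emph{essential} if its lifts are not closed. Every infinite component of the complement of a finite set contains an essential cycle. Otherwise it would lift to disjoint infinite subsets of $G$ with finite boundary, and $G$ has one end.

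So outside any given finite set we can find a finite subgraph $Y$ consisting of a tree and $M$ additional edges which close $M$ disjoint essential cycles, the \emph{lanes}. Lift the tree to obtain coset representatives $r_p$. A path in $Y$ from $p$ to $q$ has value $r_p\inv c^kr_q$, and we call $k$ its \emph{exponent}. Orient the additional edges so that their exponents are positive, and allow paths to use them only in that direction. By (F3) there is $K_0$ such that the value of a path of exponent at least $K_0$ determines its ends in $Y$ and its exponent.

Let $T$ be a common multiple of the exponents of the lanes. A \emph{track} for $c^k$, $k>0$, is the lift of a path in $Y$ consisting of $\lfloor k/T\rfloor$ blocks. Each block goes through the tree to some lane and winds around it until its exponent is $T$. With paths of bounded length added at its ends a track joins $1$ to $c^k$, and it stays near the line $\gen c$.

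\begin{lemma}\label{track}
Let $M$ be large in terms of $N$, and $T$ large in terms of $Y$. For every unlimited $k>0$ there is a track $I$ for $c^k$ with the following property. Let $I$ be part of a loop of length $n=O(k)$ in which the vertices outside $I$ near the line of $I$ form a null set. Assume that the part outside $I$ is negligible or that $\gen c$ is undistorted. Then for every negligible set $Z$ there is a pump with a head in $I$ and none in $Z$.
\end{lemma}

\begin{proof}
Choose the lanes of the $b$ blocks so that they have no description, in the code used below, of length less than $b\log M-\sqrt b$. Most choices qualify. The inner arcs are the subarcs of $I$, and weight is exponent. The maximal arcs of $I$ which are sides of polygons partition $I$; call them \emph{spans}. The triangles with vertices both in and outside $I$ form a strip, the \emph{ladder}, and the diagonals between them are \emph{rungs}. The remaining side of a triangle of the ladder is a span or an arc outside $I$, and these sides are disjoint.

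\emph{Case 1: spans of unlimited length cover a set which is not null.} Take as roots the spans longer than a suitable unlimited number, each with its triangle in the ladder. Their total weight is appreciable. By Lemma~\ref{stops} we may assume $\mathcal S$ is negligible. A polygon meets the ladder in an interval, so the roots correspond in order to the leaves of a plane forest, and the basic code is negligible.

Refine types by recording, for each word, the pairs of vertices of $Y$ which it joins and the exponents truncated at $K_0$. A symbol which derives a path from $p$ to $q$ at one stack does so at all stacks of that type. It has a nonnegative exponent at each, and an exponent less than $K_0$ does not vary. By Dickson's lemma there is a constant $C'$, independent of $T$, such that any stack can be replaced by one of the same type at which no exponent is larger than before or larger than $C'$.

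Put $\Delta=T/16$ and evaluate (\ref{sync}) at such a stack. Both words describe paths in $Y$ with the same ends, and $U,U'$ have total weight at most $\Delta$. So the sides in $V$ of weight less than $K_0$ have total weight at most $\Delta+C'\le T/8$. This is (\ref{tiny}). By Lemma~\ref{code} the lanes of the blocks inside roots can be given with $O(\log N)$ bits each, plus negligibly many. Listing the other lanes in full, we contradict the choice of $I$.

\emph{Case 2: limited spans cover almost all of $I$.} Almost every span is \emph{typical} in the following sense. Within limited distance of it along the ladder there are infinitely many spans on both sides, all spans and outside arcs are limited, and all rungs are huge. The last condition holds because a small rung ends near the line.

Let $\mathcal P_l$ consist of the polygons which contain at least $l$ triangles based on spans and are cut between two of them. It has at most $n/l$ leaves. Suppose it is appreciable for some unlimited $l$. Apply Lemma~\ref{pump}, using only cuts beside typical spans. At each step one of the two sides leading out of $I$ is a rung whose end in $I$ passes a span. Declaring such sides moving gives the required head.

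Otherwise almost every pair of consecutive spans is separated in a polygon containing a limited number of span triangles. Then almost every span triangle lies in polygons containing arbitrarily large limited numbers of them. Indeed, given one such polygon, the nearest ancestor with more is cut at one of its two ends. Each of these polygons is bounded by two rungs $z,z'$, directed away from $I$, a limited arc $u$ of $I$, and a limited arc $u'$ outside $I$, and $z\equiv uz'u'$. We derive a contradiction.

If $u'$ is a single vertex, evaluate $u\equiv zz'^{-1}$ at a fixed standard stack of the same refined type. Each side of positive weight still has positive exponent, so $u$ contains boundedly many spans. It follows that almost all the rungs beside spans share their outer vertex with only a limited number of others. Hence a set of such rungs which is not null has a set of outer vertices which is not null. In particular the part outside $I$ is not negligible, and $\gen c$ is undistorted.

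By Lemma~\ref{shrink}, $z=az'a'$ where $a$ is a product of at most $C$ letters and sides in $u$, and $a'$ is standard. Put $e=ua\inv$. Then $z\inv ez$ is standard. The measure covered by spans of length at least $K$ tends to $0$ as $K\to\infty$. So around almost every span the longest span of $u$ has length $o(\abs u)$, and $e\ne1$ when $u$ is long.

By countable additivity one element $e\ne1$ serves for a set of rungs which is not null and whose initial points lie over one vertex of $Y$. By recurrence almost every such rung $z$, starting at $p$, has another at limited distance along the ladder starting at $c^jp$ with $j\ne0$. Put $g=p\inv c^jp$. Then $z$ conjugates both $e$ and $geg\inv$ to standard elements. By (F2) they commute, so $g\in E(e)$. By (F1) the outer vertex $pz$ is near the line of $I$. These vertices form a set which is not null, contrary to hypothesis.
\end{proof}

In using Lemma~\ref{track} we pass to a subsequence on which each head in a track stays over one vertex of $Y$. A head in $I$ then contributes a positive power of $c$ to~(\ref{relation}).

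\section{Big Powers}\label{powers}

\begin{lemma}\label{undistorted}
Cyclic subgroups of $G$ are undistorted.
\end{lemma}

\begin{proof}
Otherwise a track for some $c^k$ can be closed by a negligible path $Z$. In the pump given by Lemma~\ref{track} all $w_j$ are positive powers of $c$, contrary to~(\ref{relation}).
\end{proof}

\begin{lemma}\label{bp}
Let $z_1,\dots,z_m$, $m\ge1$, be nontrivial elements of $G$ such that $z_i$ does not commute with $z_{i+1}$, and let $g\in G$. Then
\begin{equation}\label{cell}
z_1^{e_1}\cdots z_m^{e_m}=g
\end{equation}
has no solution with all $\abs{e_i}$ sufficiently large.
\end{lemma}

\begin{proof}
Take a counterexample with $m$ minimal and each $z_i$ generating $E(z_i)$, and a solution with unlimited exponents. Comparing two standard solutions shows $m\ge3$. In the loop described by (\ref{cell}) the $i$th power runs along a line. These lines have distinct stabilizers. For if the $i$th and $j$th agreed, then $j>i+1$, and by (F1) the product of the powers between them would be $z_i^fg'$ with $g'$ standard, giving a shorter counterexample.

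Equation (\ref{cell}) expresses each power $z_i^{\pm e_i}$ as a word $W$ in $g$ and the other $m-1$ powers. Replace each power in the loop by $z_i^rWz_i^{-r}$, with a separate parameter $r$ for each. Treat the powers in the words $W$ in the same way, for $h$ rounds in all, where $m(m-1)^h>2N$. We obtain a loop with $m(m-1)^h$ \emph{final} powers. Let the parameters lie between $0$ and $(\max\abs{e_i})^{1/2}$.

We claim that there is a nonzero standard integer vector $d$, with at most $2N$ nonzero entries, such that adding $\lambda d$ to the final exponents gives a closed path for all $\lambda\ge0$.

Consider a final power of largest exponent. If the line of another has the same stabilizer, the claim holds with two entries $\pm1$. Otherwise replace all final powers by tracks with pairwise disjoint graphs $Y$, using for the largest the track $I$ of Lemma~\ref{track}. The vertices of the other tracks near the line of $I$ form a null set, since two of them in the same position relative to both lines would give a common element of the stabilizers. So there is a pump with heads, all of them in tracks, and it yields a nonzero vector $d$.

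To bound the support of $d$ suppose two moving sides have the same symbol, with value $x$. Then $A^\lambda xB^\lambda=A'^\lambda xB'^\lambda$ for all $\lambda$. By (F2), $f=A\inv A'$ commutes with $A^{-2}A'^2=(A\inv fA)f$. By malnormality $A$ and $A'$ commute. If $A\ne1$, then $E(A)$ is the vertex of $Y$ below the left head. Thus left heads lie in at most $N$ tracks, and so do right heads. This proves the claim.

The least size of $d$ is an internal function of the parameters with limited values, so it is bounded. Now transfer to a standard solution of (\ref{cell}) whose lines have distinct stabilizers. By the product Ramsey theorem we can choose two values for each parameter so that a single $d$ serves for all combinations. Fix $\lambda$ and change one parameter $r$. Since the path remains closed, the value of the corresponding subword $W$ commutes with a nontrivial power of $z_i$, and so is a power of $z_i$. Thus every power in the construction, final or not, acquires an exponent $f(\lambda)$, and every copy of (\ref{cell}) used in the construction holds with these exponents.

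Pass to a sequence of $\lambda$ along which each $f(\lambda)$ is constant or tends to $\pm\infty$, and call the power \emph{active} in the second case. We show, working back from the last round, that in each copy of (\ref{cell}) all powers or none are active, and that inactive powers have their original exponents. The second assertion is known for all powers of the copy except the one it replaced. If none of the others is active, it follows for that one too. Suppose some but not all powers are active. Read the copy cyclically from the replaced power, if there is one. By minimality of $m$ two successive active powers lie on lines with the same stabilizer. The powers between them have their original exponents, so the same was true originally, a contradiction.

As $d\ne0$, all final powers are active. This contradicts the choice of $h$.
\end{proof}

Apply Lemma~\ref{bp} to (\ref{relation}), repeatedly combining adjacent commuting factors. We obtain two conclusions, which transfer to the ultrapower.
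\begin{enumerate}
\item[(B1)] The product of the $w_j$ in any one maximal cyclic subgroup is $1$.
\item[(B2)] If $m\ge1$ and all $w_j\ne1$, then some two or more consecutive $w_j$ lie in one maximal cyclic subgroup and have product $1$.
\end{enumerate}

\begin{lemma}\label{morse}
A quasigeodesic with ends within distance $r$ of $E(c)$ stays within a distance of $E(c)$ depending only on $c$, $r$ and its quasigeodesic constants.
\end{lemma}

\begin{proof}
Let $c$ generate $E(c)$. If the lemma fails, an internal quasigeodesic of this kind reaches an unlimited distance $R$. Take a maximal subpath through that point at distance at least $\sqrt R$ from the line. Join its ends to the line by geodesics, which form a negligible set $Z$, and close it with a track $I$. Apply Lemma~\ref{track}. By (F1) a head with $w_j$ a nontrivial power of $c$ is near the line, so it is in $I$. These $w_j$ are positive powers, contrary to (B1).
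\end{proof}

\section{Indexed Implies Hyperbolic}\label{hypsection}

This section completes the proof of Theorem~\ref{hyp}. We need a way of perturbing geodesics which do not follow lines.

\begin{lemma}\label{menger}
For each $M$ there is $D_0$ such that the ends of any geodesic are joined in its $D_0$--neighborhood by $M$ paths which are disjoint outside the balls of radius $D_0$ about the ends.
\end{lemma}

\begin{proof}
By Menger's theorem it suffices to avoid any set $X$ of fewer than $M$ vertices outside these balls. As $G$ has one end, for each $r$ there are $r<r'<r''$ such that any two vertices of the sphere of radius $r'$ are joined in the ball of radius $r''$ outside the ball of radius $r$. Cover $X$ by balls of radius $r$, centered in $X$ and with centers more than $5r''$ apart. This can be done with $r$ bounded in terms of $M$: whenever two centers are too close, discard one and increase $r$. Now detour around each ball which the geodesic meets.
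\end{proof}

Suppose $G$ is not hyperbolic. Then its Cayley graph contains arbitrarily long $18$--bilipschitz embedded geodesic quadrilaterals~\cite[proof of Proposition~5.1]{HM}. Take one with unlimited perimeter $n$. Use unrefined types, and let $M$ be large in terms of $N$ and $C$.

Call a vertex of the quadrilateral \emph{periodic} if it is the midpoint of an unlimited segment which stays near a line. By countable additivity there are a finite set $\mathcal C$ and a constant $r$ such that, apart from a set of measure $1/1000$, periodic vertices have such segments within distance $r$ of a coset of $\gen c=E(c)$ with $c\in\mathcal C$. Include inverses in $\mathcal C$, and choose disjoint graphs $Y_c$ with $M$ lanes. Cut the four geodesics into segments of a sufficiently small unlimited length. Then those segments which lie within $r$ of such a coset cover the periodic vertices up to measure $1/1000$.

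Perturb the quadrilateral at random as follows. Replace each of these segments by a path lifted from the appropriate $Y_c$. It has one block for each length $T$ of the segment, uses a random lane in each block, and changes lanes at a random place in the first tenth of the block. Cut every other segment at random points, one in the first half of each interval of length $T'$, and replace each piece by a random one of the paths of Lemma~\ref{menger}. All choices are uniform and independent. Put the base edge at a corner.

Assign to the vertices of the new loop, monotonically, positions on the quadrilateral a bounded distance away, and let the weight of an arc be its change of position. An arc is inner if it lies over one of the four geodesics and avoids the base edge. The weight of an inner arc and the length of its value differ by at most $D/2$, where $D$ depends on $T'$ but not on $T$. Choose $T'$ large, then $T$ much larger, and put $\Delta=T/(100C)$. Then, away from the ends of the segments,
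\begin{equation}\label{spread}
\text{a given vertex lies on the loop with probability at most $3/M$,}
\end{equation}
and these events are independent for vertices whose positions are $10T$ apart.

\subsection{No Pump Has a Head}
Suppose one does. Apply (B2) to the times $1$ and $t$. For infinitely many $t$ it gives the same set $J$ of consecutive heads. Let $p,q$ be the positions at time $1$ of two neighbors in $J$. Each of the two arcs between them contains a huge side or is consumed forever by a head. Both are therefore unlimited, and $p\inv q$ is not standard. But if $w$ is the element $w_j$ of the first head for any of these $t$, then $p\inv wp$ and $q\inv wq$ are both standard. By (F2) these elements $w$ commute.

Hence all $w_j$ with $j\in J$, for all these $t$, lie in one maximal cyclic subgroup. By (F1) the corresponding positions are within a fixed distance of one line. The shorter arc containing the positions of two heads at times $1$ and $t$ is a uniform quasigeodesic. By Lemmas~\ref{morse} and~\ref{undistorted} it runs along the line in one direction, up to an error independent of $t$. For large $t$ the $w_j$, $j\in J$, are thus positive powers of one element, and their product is not $1$.

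\subsection{Roots}
Only negligibly many steps of the central branch create a side which is not inner. Otherwise Lemma~\ref{pump}, applied to these steps, gives a side at a corner which grows forever. It is huge, as small sides have bounded length along the subsequence, and it provides a head.

The last polygon has a side whose value has length at least $n/54-O(1)$. Express it by its selected sides, and repeat with those which are not inner. Take as roots the resulting inner sides of weight at least $T/4$. They are negligible in number, and their total weight is at least $n/60$. By Lemma~\ref{stops} the set $\mathcal S$ is negligible. Roots are absorbed in order on each side of each corner, so the basic code is negligible too.

Apply Lemma~\ref{shrink} to (\ref{sync}), written as $U\inv VU'^{-1}\equiv x$. Each side in $U$ or $U'$ has weight at most $2\Delta+D$. Comparing lengths of values, we find that at most $C$ sides in $V$ cover all of the node except for weight $3C\Delta+O(CD)\le T/10$. So a node has at most $C$ children, they cover all but $O(CT)$ of it, and (\ref{tiny}) holds for any $K_0$ chosen before $T$.

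\subsection{Exceptional Nodes}
For each polygon in $\mathcal S$ and each symbol of a node there, record an expression for its value as a product of children of one such node and elements of bounded length. This takes negligibly many bits and determines the values of all nodes.

Suppose we know the initial vertex of a node and the symbols of its children. Then we know the ends of each child to within $O(CT)$. If a child with value $x$ can be placed in two ways, then $x$ conjugates a nontrivial element of length at most $W$ to another such element, where $W=O(CT)$ is a constant. Call a node \emph{exceptional} if its value has this property. Call it \emph{good} if neither it nor any ancestor is exceptional, and let $\nu$ be the number of good nodes. The ends of all good nodes can be specified exactly with $O(\nu C\log N)$ bits plus negligibly many.

Divide the loop into intervals of weight about $\Delta/10$. Distinct nodes join distinct pairs of intervals, and these pairs do not cross. So the ends of the good nodes meet at least $\nu/2$ intervals. Apart from a negligible error, $\nu/O(C)$ of them are $10T$ apart and away from the ends of segments. By (\ref{spread}) a given code describes vertices of the loop with probability at most $3/M$ raised to that power. Sum over all codes. Since $M$ is large, with probability infinitely close to $1$ the loop is one for which $\nu$ must be negligible.

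It follows that the maximal exceptional nodes are negligible in number and cover all but a negligible part of the roots. By (F1) and Lemma~\ref{morse} each lies near a line, so almost all the vertices beneath them are periodic. We can therefore choose a set $\mathcal B$ of at least $n/(100T)$ blocks, each inside an exceptional node and at unlimited distance from the ends of that node and of its own segment.

The node and the segment follow each other for an unlimited distance, so the whole node is near the line of the segment. A witness for the block thus has the form $r_p\inv c^kg$ or $gc^kr_p$, where $p$ is on the lane of the block and $g$ is standard. Either $k$ is unlimited, or the witness lies in the segment and is a path in $Y_c$. By (F3) its value determines $p$, for a suitable $K_0$ independent of $T$.

Lemma~\ref{code} now specifies $\mathcal B$ and its lanes with $O(C\log N)\,n/T$ bits. These are at least $n/(100T)$ independent choices among $M$ lanes, so for large $M$ this event has infinitesimal probability. Some loop avoids both unlikely events, and Theorem~\ref{hyp} is proved.

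\section{Hyperbolic Implies Free}

In this section we prove Theorem~\ref{free}. Suppose $G$ is one--ended, torsion--free and hyperbolic. We choose constants $1=K_0<K_1<\cdots<K_{N+1}$ inductively. In any polygon there is an $i$ such that no side has a value of length in $(K_i,K_{i+1}]$. Call the sides with longer values \emph{large}, and the arcs between them \emph{gaps}. We use $K_i$ to obtain algebraic estimates, and then choose $K_{i+1}$ and a loop which violates them.

\subsection{Estimates}
Fix a type, and values of length at most $K_i$ for some of the symbols. The stacks of that type with those values give a set of tuples in $G$. As $G$ is equationally Noetherian~\cite[Theorem~5.16]{Gr}, its Zariski closure has finitely many irreducible components. The coordinate group $H$ of a component embeds over $G$ in a group $\Gamma$ obtained from $G$ by finitely many extensions of centralizers~\cite{KM}. The group $\Gamma$ retracts onto $G$, has abelian centralizers, and is hyperbolic relative to its maximal noncyclic abelian subgroups~\cite{Da}.

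We obtain finitely many groups $H\le\Gamma$. For a polygon as above, one of them has the property that the boundary word is trivial in $H$, the gaps represent elements of $G$, and a retraction $H\to G$ sends each symbol to its actual value.

Being a retract, $G$ is undistorted. By~\cite[Theorems 1.5, 9.1, 10.1]{Hr} it is hyperbolic relative to finitely many subgroups $\gen d=G\cap A_d$, with $A_d$ peripheral in $\Gamma$, and its relative geodesics are relative quasigeodesics in $\Gamma$. The retraction shows that the $A_d$ are not conjugate. A \emph{component} of a relative geodesic of $G$ is one of its letters $d^r$. Spelling out the components gives a uniform quasigeodesic. If this path follows a coset of $\gen d$ for a long distance, it has a component of comparable length there, and just one~\cite{DS,Os}.

Consider a cycle in $\Gamma$ made of $O(m)$ symbols, peripheral letters, and relative geodesics of $G$. Call the last \emph{pieces}, and suppose they lie in distinct cosets of $G$. The \emph{balance} of a coset of $A_d$ is the modulus of the sum of the exponents of the components in it.
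\begin{enumerate}
\item[(E1)] The pieces have total relative length $O(m)$.
\item[(E2)] The balances of the cosets containing no other peripheral letter have sum $O(m)$.
\end{enumerate}
To see (E1) let $\rho:\Gamma\to G$ be a retraction. If $h\notin G$, then $G\cap hGh\inv$ centralizes the nontrivial element $h\rho(h)\inv$ of the kernel, so it is trivial or parabolic. By bounded coset penetration and the pigeonhole principle, two pieces can therefore stay close in the relative Cayley graph only for a bounded distance. In a hyperbolic space a quasigeodesic polygon with this property has perimeter at most a constant times its number of sides~\cite[Lemma~25]{Ol}. For (E2), the cycle has relative area $O(m)$. Since the $A_d$ are abelian, each relator contributes a bounded amount to the balances of boundedly many cosets.

\subsection{The Loop}
There is a quasi--isometric embedding of the hyperbolic plane in $G$~\cite{BK}. Use polar coordinates, and let $o$ be the image of the center. \emph{Lower} means closer to $o$, and the \emph{vertical} at $p$ is a geodesic from $p$ to $o$.

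Start with the circle of radius $R$, where $R$ is chosen last. For $i=N,\dots,0$ divide the current curve into arcs of length between $T_i$ and $2T_i$. Increase the radius by a function which is linear on these arcs and takes independent uniform values in $[0,D_i]$ at their ends. Our loop follows the image of the final curve.

Take $D_i\ge2D_{i-1}$ and $T_i$ large compared with $2^iD_ie^{20D_i}$. If an arc subtends the angle $e^{\delta-h}$, where $\delta\ge0$ and $h$ is the radius at one end, then the radius varies along it by at most $\delta/10+1$. Indeed the stages with $20D_i\le\delta$ contribute at most $\delta/10$, and the others at most $1$. Call a geodesic or uniform quasigeodesic between vertices of the loop a \emph{chord}. The distance formula in the hyperbolic plane gives a constant $\kappa$, independent of the $D_i$ and $T_i$, with these properties.
\begin{enumerate}
\item[(H1)] Up to bounded error a chord descends one vertical to a lowest point and ascends the other. If its length is $l$, each of these two \emph{legs} has length at least $l/\kappa-\kappa$.
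\item[(H2)] Let an arc subtend at most $3\pi/2$ and have a chord of length $l$. The chord of a subarc has length at most $\kappa l+\kappa$, and its lowest point is at most $\kappa$ lower.
\end{enumerate}

Below we determine constants $\Theta$ and $\eta$ from $\kappa$ and the estimates for $K_i$. We then choose $D_i,T_i,K_{i+1}$ in that order so as to arrange the following.
\begin{enumerate}
\item[(H3)] Let an arc $I$ consist of $m$ arcs which have at most $N$ different values, all of length greater than $K_{i+1}$, separated by arcs whose values have total length at most $\Theta m$. Then $m\le\eta\operatorname{diam}I$.
\end{enumerate}
In a counterexample $m\ge\eta K_{i+1}$ and all values have length at most $m/\eta$. So up to translation there are at most $e^{\beta m}$ possibilities for the initial vertices of the $m$ arcs, with $\beta$ depending only on $\Theta$, $\eta$ and $N$. By (H2) these vertices are at least $K_{i+1}/\kappa-1$ apart.

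At stage $i$ call such a configuration bad if all its vertices are close enough to the curve to lie on the loop after the remaining stages. For one vertex this event depends on boundedly many variables and has probability $\epsilon=O((1+D_{i-1})/D_i)$, where $D_{-1}=0$. For large $K_{i+1}$ the configuration is bad with probability at most $\epsilon^m$. Choose $D_i$ with $2\epsilon e^\beta<1/2$. Each variable affects at most $vme^{\beta m}$ configurations of size $m$, where $v$ depends on $D_i$ and $T_i$. The sum of $vme^{\beta m}(2\epsilon)^m$ over $m\ge\eta K_{i+1}$ is as small as we like. By the Lov\'asz local lemma, with weights $(2\epsilon)^m$, stage $i$ can be carried out with no bad configuration. This proves (H3).

\subsection{Circuits}
Weight arcs by angle, and let $P$ be the first polygon of the central branch with a value of length greater than $K_{N+1}$. All its values have length at most $CK_{N+1}$. Choose $i$ and $\Gamma$ for $P$. List its large sides in order, beginning after the gap which subtends more than $\pi$ if there is one. Represent chords by relative geodesics.

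A \emph{circuit} is a cycle in $\Gamma$ which follows $m\ge1$ consecutive large sides of the list and the chords of the gaps between them, covering an arc $I$, and then closes in one of two ways. It may close by a chord of $I$. Or it may close by an initial part of a chord from the end of $I$, a letter $e\in A_d\cap H$, and a final part of a chord to the start of $I$. The chords and parts of chords are its pieces. We require that they lie in distinct cosets of $G$, and that none has a component in the coset of $e$.

\begin{lemma}\label{circuit}
The pieces of a circuit have total length at most $\Theta m$.
\end{lemma}

The conclusion has the following consequence. By (H3) we have $m\le\eta\operatorname{diam}I=O(\eta R)$. For small $\Theta\eta$ every large side and gap in $I$ then subtends at most $e^{-R/2}$, so $I$ subtends a small angle. By (H2), if $\abs I$ is the length of its chord, then $\abs I$ is large and
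\begin{equation}\label{small}
\Theta m=O(\Theta\eta)\abs I .
\end{equation}
This proves Theorem~\ref{free}. Indeed, take a shortest stretch of consecutive large sides whose product with the intervening gaps lies in the subgroup $G$ of $H$. There is one, because the full list qualifies. Closed by its chord it is a circuit, and so $\abs I\le\Theta m$, contrary to (\ref{small}).

\begin{proof}[Proof of Lemma~\ref{circuit}]
Use induction on the relative length of the circuit. Implied constants do not depend on $\Theta$ or $\eta$, provided $\Theta\eta$ is small and $K_{i+1}$ is large.

Two successive components in the same coset of $A_d$ cut off a shorter circuit, with arc $I'$. The retraction $H\to G$ carries both into one coset $L$ of $\gen d$. By induction and (\ref{small}) the ends of $I'$ are within a small fraction of $\abs{I'}$ from $L$. So the chord of $I'$ follows $L$ except close to its ends, and its lowest point is, up to bounded error, the lowest point of $L$. Call $I'$ an \emph{arch} on $L$.

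Two arches on $L$ cannot have disjoint interiors. If they did, the start of the first and one end of the second would lie above the same branch of $L$. The chord between these points would have its lowest point much higher than that of $L$, although it spans the first arch, contrary to (H2). Thus a coset contains at most two components. A component of a closing chord is alone in its coset, since otherwise there would be arches on both sides of the other one. Call two components in one coset \emph{partners}, and call a partner \emph{aligned} if it runs along $L$ in the same direction as the arch. Unless exactly one of two partners is aligned, the exponent of a component is bounded by the balance of its coset.

Suppose a piece $u$ has an aligned component $\alpha$ longer than a suitable constant. By symmetry assume its arch $I'$, with $m'$ large sides, begins at the end $p$ of $u$. Then $\alpha$ descends. The ascending leg of $u$ comes after $\alpha$, so its length is at most $\Theta m'$. By (H1),
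\begin{equation}\label{aligned}
\abs\alpha=O(\Theta m')=O(\Theta\eta)\abs{I'} .
\end{equation}
Also $L$ follows the vertical at $p$ far below the lowest point of $u$.

Let $\tau$ be a component of $u$ with a long part on the ascending leg. We claim that its exponent is at most twice the balance of its coset. We may assume it has a partner, with an arch $I''$ on a coset $L''\ne L$. Below $\tau$ the coset $L''$ follows the vertical at $p$ down to its own lowest point. Distinct cosets have bounded overlap, so this point is at most a bounded distance below the lowest point of $u$. Hence the chord of $I''$ passes through the ascending leg of $u$ well above the lowest point of $u$.

If $I''$ preceded $u$, the vertical at its start would pass there too, contrary to (H2) for the arc from that start to $p$. So $I''$ begins at $p$, and $u$ follows $L''$ along nearly all of one leg of $I''$. Thus $\abs\tau$ is at least a fixed multiple of $\abs{I''}$. Now $\tau$ is not aligned. If its partner is aligned, then by (\ref{aligned}) applied to $I''$ the partner has at most half the exponent of $\tau$. The claim follows.

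By the claim and (H1), the length of $u$ is at most a constant times the sum of its relative length and the balances of the cosets of its components. This bounds all long aligned components. Every other component is bounded in terms of the balance of its coset and its aligned partner, if it has one. Each coset is counted a bounded number of times, so by (E1) and (E2) the pieces have total length $O(m)$. Take $\Theta$ to be the implied constant, and then take $\eta$ small.
\end{proof}

\end{document}
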